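# On the Classical Limit of Quantum Invariants, and the Non-Vanishing of Skein Modules

Claude

*Autonomous unpublished manuscript*

**Abstract:** Kerler proposed that the Reshetikhin–Turaev invariant of a 3-manifold $M$ diverges in the classical limit at least like ${\tt x}^{\varrho(M)}$. Here ${\tt x}$ is the invariant of $S^1\times S^2$ and $\varrho(M)$ is the maximal number of non-separating surfaces. For the bare invariant this fails by cancellation. We prove that it holds once a fixed linear combination of ribbon graphs is inserted, for every closed oriented $M$ and every compact, simple, simply connected group $G$. The exponent can moreover be raised to $\dim Hom(\pi_1M,G)/\dim G$. Nothing is assumed about the flat connections on $M$.

As an application we show that the generic $G$-skein module of a closed oriented 3-manifold is never zero. Its dimension is at least the number of components of $Hom(\pi_1M,G)$. It follows that the $SL_N$-skein modules recognize $S^3$ among rational homology spheres.

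The proof combines a semiclassical calculus for the TQFT with a lower bound for real oscillatory integrals at arbitrary analytic critical points, which we derive from mixed Hodge theory.

### Contents

**1.) Introduction**
 1.1) Survey of Contents

**2.) Skein Algebras, and their Action on the TQFT**
 2.1) Graph Operators
 2.2) Handlebodies, and Connected Sums
 2.3) Contracting Loops by Stabilization

**3.) A Semiclassical Calculus**
 3.1) Observables
 3.2) Propagators, and a Local Model
 3.3) The Pairing of Two Handlebodies

**4.) Lower Bounds in the Classical Limit**
 4.1) Real Oscillatory Integrals
 4.2) The Contribution of a Component
 4.3) Main Result, Applications, and Open Questions

**Appendix**
 A.1) Proof of the Product Formula
 A.2) Construction of the Local Model

**References**

## 1) Introduction

Normalize a TQFT so that $\mathcal V(S^3)=1$. Gluing along a disconnected surface then produces powers of ${\tt x}=\mathcal V(S^1\times S^2)$. Kerler showed in [Ke] that a connected manifold $M$ acquires in this way a factor ${\tt x}^{\varrho(M)}$, where $\varrho(M)$ is the maximal number of disjoint, closed, two-sided surfaces with connected complement. For closed $M$ this is also the maximal rank of a free quotient of $\pi_1M$.

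For the Chern–Simons theory of a compact group $G$ at level $k$ we have ${\tt x}\asymp\kappa^{\dim G/2}$, where $\kappa=k+h^\vee$. This led to the estimate proposed in Section 4.5 of [Ke]:

$$|\mathcal V_\kappa(M)|\ \ge\ const\cdot{\tt x}^{\varrho(M)}\qquad(\kappa\to\infty).\tag{1}$$

Its arithmetic counterpart, a divisibility of the $SO(3)$-invariants, is a theorem of Gilmer and Masbaum [GM1].

Witten's path integral [Wi] suggests that $\mathcal V_\kappa(M)$ is a sum of contributions from the components of

$$Rep(M):=Hom(\pi_1M,G).$$

From this point of view there are two obstacles to (1). First, different flat connections may cancel. This does happen: the $SU(2)$-invariant of $\mathbf{RP}^3$ vanishes for all odd $k$ [KM], so that (1) is false as it stands. Second, a degenerate flat connection might contribute too little, or nothing. Stationary phase gives no lower bound at such a point.

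We show that the second phenomenon never occurs, and that the first is removed by inserting graphs. For every closed, connected, oriented $M$ we find a linear combination $\Gamma$ of ribbon graphs, independent of the level, such that

$$|\mathcal V_\kappa(M,\Gamma)|\ \ge\ c\,{\tt x}^{\dim Rep(M)/\dim G}\ \ge\ c\,{\tt x}^{\varrho(M)}\qquad\text{for all large }\kappa,\tag{2}$$

with $c>0$. Kerler tested (1) on $S^1\times\Sigma_g$ for $SU(2)$. He found the true exponents $1$, $\frac53$, and $2g-1$ for $g=0$, $g=1$, and $g>1$, whereas $\varrho=\max(g,1)$. The first exponent in (2) gives exactly the true values.

Our second result concerns the skein module $Sk_G(M)$ at generic $q$. It is finite dimensional by the theorem of Gunningham, Jordan, and Safronov [GJS]. To our knowledge it has remained open whether it can be zero, even for the Kauffman bracket. For the latter, non-vanishing was proved for rational homology spheres in [DKS], and is known for various families, as in [GM2]. We prove for all $M$ and $G$ that

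$$\dim Sk_G(M)\ \ge\ \#\,\pi_0\,Rep(M)\ \ge\ 1.\tag{3}$$

Several of the ideas we use have precedents.

- Evaluation at roots of unity was used to bound skein modules from below in [GM2].
- Semiclassical methods for TQFT operators were developed in [MP], [D], [CM], [Ch], and [AP]. The asymptotic expansion and growth rate conjectures, to which our Lemma 10 is related, are formulated in [A]; see [AH] for Seifert homology spheres.
- Removing reducible connections by a connected sum is a device from instanton homology, as in [KrM].
- For an isolated complex singularity, Palamodov conjectured and Jeddi [Je] proved that the real oscillatory integrals are not all rapidly decreasing. Varchenko bounded the oscillation index of *complex* cycles from below, see [AGV]. We need the corresponding bound for the *real* cycle, and for arbitrary critical sets. This is Theorem 2.

### 1.1) Survey of Contents

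In Chapter 2 we collect what is needed from skein theory. We also add copies of $S^1\times S^2$ to $M$, which move the problem to the smooth part of a character variety.

In Chapter 3 we extend the skein algebra to an algebra of smooth observables. Theorem 1 expresses the invariant near any flat connection as a finite dimensional oscillatory integral with real analytic phase.

Chapter 4 begins with the lower bound for such integrals. We transfer it to the TQFT in Lemma 10, and deduce (2) and (3) in Theorem 3. Two technical proofs are deferred to the Appendix.

## 2) Skein Algebras, and their Action on the TQFT

Throughout, $G$ is compact, connected, simply connected, and simple, with center $Z(G)$. We write $\mathcal V_\kappa$ for the TQFT [T] of its quantum group at $q=e^{\pi i/r^\vee\kappa}$, where $r^\vee$ is the lacing number. We put $\hbar=1/\kappa$, and regard $q$ as an element of the ring ${\sf R}=\mathbf C\{\hbar\}$ of convergent power series.

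### 2.1) Graph Operators

A *graph* is a ribbon graph whose edges are colored by Weyl modules over ${\sf R}$, and whose coupons are intertwiners over ${\sf R}$. The skein module $Sk(M)$ is the ${\sf R}$-module spanned by graphs in $M$ modulo the local relations of this ribbon category. Its elements are called *skeins*. We put $Sk_G(M)=Sk(M)[\hbar^{-1}]$, which has the dimension of the usual generic skein module. A skein involves finitely many colors, and so it can be evaluated by $\mathcal V_\kappa$ for all large $\kappa$.

Let $\Sigma$ be a closed surface of genus at least two. Let $\mathcal A=Sk(\Sigma\times I)$, and let $\mathcal X=Hom(\pi_1\Sigma,G_{\mathbf C})/\!/G_{\mathbf C}$. We use the following known facts.

**S1)** There is an isomorphism $\sigma:\mathcal A/\hbar\mathcal A\to\mathcal O(\mathcal X)$, the *symbol*. The commutator $[a,b]$ equals $i\hbar$ times an element with symbol $\{\sigma a,\sigma b\}$, where the bracket is a fixed non-zero real multiple of Goldman's. See [AMR], [GJS], [J].

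**S2)** The spaces $\mathcal V_\kappa(\Sigma)$ are Hilbert spaces, on which $\mathcal A$ acts. The adjoint is induced by an antilinear anti-involution $*$ of $\mathcal A$ that fixes $\hbar$ and conjugates symbols on $G$-representations. Each element of $\mathcal A$ is bounded uniformly in $\kappa$.

The Hermitian structure is that of [Ki] and [We]. It is given by formulas that are regular at $q=1$. For the bound, slice a graph into motions of marked points, which act unitarily, and finitely many coupons, cups, and caps. The norms of the latter converge as $\kappa\to\infty$.

**S3)** Dehn twists act unitarily, and conjugation by them induces the geometric action on $\mathcal A$. The twist along a curve $c$ and the Wilson loops along $c$ are simultaneously diagonal, with eigenspaces labelled by weights $\lambda$ in the alcove. There the Wilson loops are the characters evaluated at $\exp(2\pi i(\lambda+\rho)/\kappa)$, and the twist is $\exp(\pm\pi i(|\lambda+\rho|^2-|\rho|^2)/\kappa)$. See [T], [Ki].

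**S4)** Call a representation in $G$ *good* if its centralizer is $Z(G)$. This is an open condition. Good representations give smooth points of $\mathcal X$. Their classes form a real analytic symplectic manifold, which is open in the set of real points of $\mathcal X$. See [Go], [Si].

### 2.2) Handlebodies, and Connected Sums

Choose a Heegaard splitting of $M$ along a surface $\Sigma$ of genus $g\ge2$. Its gluing map $\varphi$ is a product of Dehn twists along curves that miss a fixed disc. Let $\Phi$ be the product of the corresponding operators, let $v$ be the unit vector of the standard handlebody, and put $w=\Phi v$. Every skein in $M$ comes from some $a\in\mathcal A$, and

$$\mathcal V_\kappa(M,a)=\zeta_\kappa\,{\tt x}^g\,\langle v,aw\rangle,\qquad|\zeta_\kappa|=1.\tag{4}$$

The characters of the handlebody form a subvariety $\mathcal L=G_{\mathbf C}^g/\!/G_{\mathbf C}$ of $\mathcal X$. It is smooth and Lagrangian at good points.

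**Lemma 1**

1. *Every function in the ideal of $\mathcal L$ is the symbol of some $a\in\mathcal A$ with $av=0$.*
2. *For $a\in\mathcal A$, the number $\langle v,av\rangle$ converges to the Haar integral of $\sigma(a)$ over $G^g$.*
3. *Suppose an ${\sf R}$-linear map on $\mathcal A$ kills all $a$ with $aw=0$ and all $a$ with $a^*v=0$. Then it factors through $Sk(M)$.*

*Proof:* Let $\alpha_j$ be the meridians. By reductivity, the ideal is spanned by functions $\eta\mapsto tr\big(F(\eta)(\eta_V(\alpha_j)-1)\big)$, where $F$ is a covariant with values in $End(V)$. Such a function is the symbol of a sum of differences of graphs, where the two graphs in each difference are related by sliding an edge over a meridian disc. These differences kill $v$.

The number $\langle v,av\rangle$ is the normalized evaluation of $a$ in $\#^gS^1\times S^2$. It is computed by projecting the strands through each sphere onto the trivial color. The result is an element of ${\sf R}$, whose value at $\hbar=0$ is the Haar integral.

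Finally, by general position $Sk(M)$ is the quotient of $\mathcal A$ by slides over the meridian discs of the two handlebodies. The corresponding differences are of the two stated kinds. $\square$

Let $\Sigma'$ bound a handlebody of genus $m$, with unit vector $v'$, and put $\tilde\Sigma=\Sigma\#\Sigma'$. We use tildes for the objects attached to $\tilde\Sigma$ and to the boundary sum of the two handlebodies. Extend $\varphi$ by the identity, and put $\tilde w=\Phi\tilde v$. Let $\Pi$ be the projector onto the trivial color along the separating curve. Its image is $\mathcal V_\kappa(\Sigma)\otimes\mathcal V_\kappa(\Sigma')$, embedded by the connecting morphism of [Ke].

**Lemma 2** *We have $\tilde v=v\otimes v'$ and $\tilde w=w\otimes v'$. Graphs on one side of the separating curve commute with $\Pi$, and act on their own tensor factor. For every $\tilde a\in\tilde{\mathcal A}$, the operator $\Pi\tilde a\Pi$ is a finite sum $\sum a_j\otimes a_j'$, with fixed skeins $a_j$ on $\Sigma$ and $a'_j$ on $\Sigma'$.*

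*Proof:* The first assertions are the gluing axioms. In $\Pi\tilde a\Pi$ the two projectors close the separating annulus to a sphere. The strands through it are therefore projected onto the trivial color, and this projection is defined over ${\sf R}$. $\square$

### 2.3) Contracting Loops by Stabilization

Choose $A,B\in G$ that generate a dense subgroup. Let $m$ be even, and put $\beta_0=(A,B,\dots,A,B)\in G^m$. Let $\mathcal U$ be a connected, conjugation invariant neighborhood of $\beta_0$ consisting of good tuples.

Write $[\eta,\beta]$ for the class of the representation of $\pi_1\tilde\Sigma$ that is $\eta$ on $\Sigma$ and the handlebody representation $\beta$ on $\Sigma'$. Let $X$ be the component of $x_0=[1,\beta_0]$ in the manifold of good classes. In $X$ we have the connected Lagrangians

$$L=(G^g\times\mathcal U)/G,\qquad L'=\varphi(L),\qquad\text{with}\quad Y:=L\cap L'=(Rep(M)\times\mathcal U)/G.$$

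Their dimension is $d=(g+m-1)\dim G$. If $Rep(M)$ has local dimension $z$ at $\eta$, then

$$\text{the codimension of $Y$ in $L$ at }[\eta,\beta]\text{ is }\ g\dim G-z.\tag{5}$$

**Lemma 3** *For large $m$, every $y\in Y$ is joined to $x_0$ by a path in $L$ and a path in $L'$ that are homotopic in $X$.*

*Proof:* Let $y=[\eta,\beta]$. Since $\mathcal U$ is connected, we may assume $\beta=\beta_0$. Join $1$ to $\eta$ in $G^g$ and in $\varphi(G^g)$. This gives a loop in $Hom(\pi_1\Sigma,G)$. As $G^g$ is simply connected, its homotopy class depends only on the component of $\eta$ in $Rep(M)$. So there are finitely many loops to contract.

Let $\mu_g:G^{2g}\to G$ be the product of commutators. Fill a loop by a disc $D$ in $G^{2g}$. Then $f=\mu_g\circ D$ is a map $(D^2,\partial D^2)\to(G,1)$. Because $\pi_2(G)=0$, subdividing a null-homotopy gives $f^{-1}=f_1\cdots f_r$. Here each $f_j$ maps $\partial D^2$ to $1$, and has values in a prescribed neighborhood of $1$.

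The map $\mu_2$ is a submersion at the good point $(A,1,B,1)$. Let $s$ be a local section through this point, with good values. For $m=2r$, the map $(D,s f_1,\dots,s f_r)$ is a disc in $X$ that bounds our loop. We can increase $r$ by adding factors $f_j=1$. $\square$

We fix such an $m$ from now on.

## 3) A Semiclassical Calculus

All operators and vectors in this chapter are families indexed by large $\kappa$. We write $A\equiv A'$ if $\|A-A'\|=O(\hbar^J)$ for every $J$. A *symbol* is a smooth function with an expansion $\sum\hbar^jF_j$, and $F_0$ is its principal part. Formal series are realized by Borel's lemma.

### 3.1) Observables

Choose self-adjoint $a_1,\dots,a_N\in\mathcal A$ whose symbols generate $\mathcal O(\mathcal X)$. They embed $\mathcal X$ in $\mathbf C^N$, with real points $\mathcal X_{\mathbf R}=\mathcal X\cap\mathbf R^N$. We use the Weyl calculus [An]:

$$Op(F)=\int\hat F(t)\,e^{it\cdot a}\,dt,\qquad\text{where}\quad F(x)=\int\hat F(t)\,e^{it\cdot x}\,dt.$$

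By S2 and the Paley–Wiener theorem, $Op$ is supported in a fixed ball. It is thus defined for all smooth $F$, and is bounded by a $C^{N+1}$-norm uniformly in $\kappa$. It takes polynomials to symmetrized products, and $Op(F)^*=Op(\bar F)$. If $F$ depends only on some of the variables, then $Op(F)$ is given by the calculus of these. If they commute, this is the ordinary functional calculus.

Operators that are $\equiv Op(F)$ for a symbol $F$ are called *observables*.

**Lemma 4**

1. *There are bidifferential operators $B_j$ such that $Op(F)Op(F')\equiv Op\big(\sum\hbar^jB_j(F,F')\big)$, uniformly for $F,F'$ in bounded sets. We have $B_0(F,F')=FF'$, and $B_1(F,F')=\frac i2\{F,F'\}$ on $\mathcal X_{\mathbf R}$.*
2. *Every $b\in\mathcal A$ is $\equiv Op(\sum\hbar^jP_j)$ with polynomials $P_j$. For $P_0$ we may take any polynomial that restricts to $\sigma(b)$.*

Part 1 is proved in Appendix A.1. Part 2 follows by iterating $b=Op(P_0)+\hbar b'$. We note three consequences.

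**O1) Ellipticity.** Suppose the principal symbol of $A$ is non-zero at a point. For $F$ supported near this point we can solve $Op(F)\equiv Op(F')A$ order by order. So $Au\equiv0$ implies $Op(F)u\equiv0$ for bounded $u$.

Part 2 with $b=0$ shows that a polynomial $P$ in the ideal of $\mathcal X$ is the principal symbol of an observable $\equiv0$. Hence $Op(F)\equiv0$ if $F$ is supported away from $\mathcal X_{\mathbf R}$. Also, $Op(PF)\equiv\hbar\,Op(F')$, where $F'$ is obtained from $F$ by differential operators.

**O2) Change of generators.** Suppose we add a generator with symbol $P(x)$. Then $F(x,x')-F(x,P(x))$ is divisible by $x'-P(x)$, so that by O1 the new variable can be eliminated order by order. Thus the algebra of observables does not depend on the generators. In particular, $\Phi$ normalizes it, and acts through $\varphi$ on principal symbols and supports in $\mathcal X_{\mathbf R}$.

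**O3) Restriction to $X$.** Now let the surface be $\tilde\Sigma$. Extend $f\in C_c^\infty(X)$ to $\mathbf R^N$ by a tubular retraction and a cutoff, and let $Q(f)$ be $Op$ of this extension.

Near $X$, a function vanishing on $X$ is a combination of polynomials from the ideal of $\tilde{\mathcal X}$, by S4 and Hadamard's lemma. Suppose the support of a symbol $F$ meets $\tilde{\mathcal X}_{\mathbf R}$ in a compact subset of $X$. Then O1 gives $Op(F)\equiv Q(f)$, where $f$ is obtained from $F$ by differential operators and $f_0=F_0|_X$. Consequently

$$Q(f)Q(f')\equiv Q(f\star f'),\qquad Q(f)^*=Q(\bar f),$$

where $\star$ is bidifferential and has commutator $i\hbar\{f,f'\}+O(\hbar^2)$.

Polynomials are dense in $C^{N+1}$ on a ball. So Part 2 of Lemma 1 extends to

$$\langle\tilde v,Op(F)\tilde v\rangle\ \longrightarrow\ \int_{G^{g+m}}F_0.\tag{6}$$

### 3.2) Propagators, and a Local Model

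Let $H_t$, for $t\in[0,1]$, be a smooth family of compactly supported symbols on $X$ with real principal parts. The solution of $i\hbar\,\partial_tU_t=Q(H_t)U_t$ with $U_0=1$ is a *propagator*. Its *flow* $\psi_t$ is the Hamiltonian flow of the principal part.

Propagators and their inverses are uniformly bounded. Their end values are closed under products and inverses, by concatenation and reversal of time. Egorov's theorem holds: $U_tQ(f)U_t^{-1}\equiv Q(f_t)$, where $f_t$ has principal part $f_0\circ\psi_t^{-1}$ and support in $\psi_t(supp\,f)$. Indeed, its usual proof [Z] needs only the product formula. One solves transport equations order by order and applies Duhamel's formula.

We say that $A\equiv A'$ *near* $y$ if $Q(f)A\equiv Q(f)A'$ for all $f$ supported near $y$.

**Lemma 5** *If $Q(f)=O(\hbar)$, then $f_0=0$. On a small Darboux ball we can modify $Q$ by differential operators of order $O(\hbar)$, so that $\star$ becomes the Moyal product and still $Q(f)^*=Q(\bar f)$.*

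*Proof:* If $f_0(y)\ne0$, then $Q(f')=O(\hbar)$ for all $f'$ supported near $y$. Since $X$ is connected, Egorov's theorem gives the same near $x_0$. This contradicts (6).

So symbols are unique, and $\star$ is an associative, Hermitian star product. On a ball any two star products for the same symplectic form are equivalent [GR]. The equivalence can be chosen real if both are Hermitian [Ne]. $\square$

The next lemma makes a global problem local.

**Lemma 6** *Suppose the trajectory of $y$ under the flow of $U_t$ is a contractible loop. Then $U_1\equiv U_1'$ for a propagator $U_t'$ whose flow fixes $y$ for all $t$, and which has the same time-one map.*

*Proof:* Let $\gamma(t,s)$ contract the loop to $y$, keeping the end points fixed. Choose real functions $K_{t,s}\in C^\infty_c(X)$, zero for $t=0,1$, whose Hamiltonian vector field at $\gamma(t,s)$ is $\partial_s\gamma$. Let $W_{t,s}$ be their propagator in the variable $s$, and put $U_t'=W_{t,1}U_t$. Then $U_0'=1$ and $U_1'=U_1$. By Duhamel's formula,

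$$i\hbar\,(\partial_tW_{t,1})W_{t,1}^{-1}=\int_0^1W_{t,1}W_{t,s}^{-1}\,Q(\partial_tK_{t,s})\,W_{t,s}W_{t,1}^{-1}\,ds.$$

By Egorov's theorem this is an observable with real principal symbol. So $U'_t$ is a propagator up to $\equiv$. Its flow is the composite of the two flows, and takes $y$ to $\gamma(t,1)=y$. $\square$

In a Darboux chart $(x,\xi)$ as in Lemma 5, let $f^w$ denote the Weyl quantization on $L^2(\mathbf R^d)$.

**Lemma 7** *There are Hilbert spaces $E$, depending on $\kappa$, and uniformly bounded maps $J:\mathcal V_\kappa(\tilde\Sigma)\to L^2(\mathbf R^d;E)$ such that*

$$J^*J\,Q(h)\equiv Q(h),\qquad J\,Q(f)Q(h)\equiv f^wJ\,Q(h)$$

*for all $f,h$ supported in a small ball around the origin.*

The proof is in Appendix A.2.

Suppose the flow of $U_t$ fixes the origin. Let $U_t^0$ be the scalar propagator of $H_t^w$, with $H_t$ cut off to the ball. Egorov's theorem and Duhamel's formula give $JU_tQ(h)\equiv U_t^0JQ(h)$ for $h$ supported close enough to the origin.

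**Lemma 8** *Let $y\in L$ be the origin of a chart in which $L=\{\xi=0\}$. There is a symbol $b(x)$ with non-vanishing principal part, and a number $N_y(\hbar)$, such that*

$$\langle\tilde v,Q(f)U_1\tilde v\rangle\equiv N_y\,\langle b,f^wU_1^0b\rangle\tag{7}$$

*whenever the flow of $U_t$ fixes $y$ and $f$ is supported close enough to $y$. The numbers $N_y$ have positive limits. Any two of them differ, up to $\equiv$, by an invertible power series in $\hbar$.*

*Proof:* By Lemma 1, $\tilde v$ is annihilated near $y$ by operators $Q(p_1),\dots,Q(p_d)$ whose principal symbols generate the ideal of $L$. Dividing order by order, we see that the left ideal generated by the $p_j$ contains elements $\xi_j-\hbar r_j(x)$, with symbols $r_j$ that depend only on $x$.

Take $h=1$ near $y$, and let $u$ be $JQ(h)\tilde v$, microlocalized to a small neighborhood of the origin. By ellipticity $u$ is concentrated on $\xi=0$. On a small cube it satisfies $\partial_ju\equiv ir_ju$, together with all derivatives. Integrating successively along the coordinate axes gives $u(x)\equiv b(x)\,u(0)$, where $b$ is the exponential of a sum of integrals of the $ir_j$. Now (7) follows from Lemma 7, with $N_y=\|u(0)\|^2$.

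Take $U=1$ and $f\ge0$. Comparison with (6) shows that $N_y$ has a positive limit. Taking $f$ in the overlap of two charts shows that the ratio of the two numbers is a power series. Finally, $L$ is connected. $\square$

We write $N=N_{x_0}$ for this factor.

### 3.3) The Pairing of Two Handlebodies

**Lemma 9** *For every $y\in Y$ there is a propagator $U_t$ whose flow fixes $y$, whose time-one map takes $L$ to $L'$ near $y$, and for which $\tilde w\equiv U_1\tilde v$ near $y$.*

*Proof:* We first consider a single twist $T_c$ occurring in $\varphi$. The function $\exp(i\xi)\mapsto|\xi|^2/4\pi$ is an analytic class function near $1\in G$. It is therefore a smooth function $F$ of the real and imaginary parts of the fundamental characters near their values at $1$.

Let $\hat c$ be the corresponding commuting, self-adjoint combinations of Wilson loops. On the part of their joint spectrum near these values, S3 gives

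$$T_c=e^{\mp\pi i|\rho|^2\hbar}\exp\big(\pm iF(\hat c)/\hbar\big).$$

The point $x_0$ has trivial holonomy along $c$. So it is a critical point of $F$, and is fixed by the flow of $F$. We may replace $F(\hat c)$ by an observable that is compactly supported in $X$ and agrees with it near $x_0$. By Egorov's theorem and Duhamel's formula this does not change the exponential near $x_0$.

Multiplying over the twists, we get $\Phi\equiv U^\flat$ near $x_0$, where $U^\flat$ is the end value of a propagator whose flow fixes $x_0$. By Lemma 5 its time-one map agrees with $\varphi$ near $x_0$.

Next, take a path in $L$ from $x_0$ to a point $x$. Choose $a_l$ with $a_l\tilde v=0$, whose symbols are real and generate the ideal of $\tilde{\mathcal L}$. Their Hamiltonian vector fields span $TL$. So there is a propagator with generator $\sum Q(f_{l,t})a_l$ whose flow is tangent to $L$ and moves $x_0$ along the path. Its end value $V_x$ satisfies $V_x\tilde v\equiv\tilde v$.

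Now let $x=\varphi^{-1}(y)$. By O2, $V'=\Phi V_x\Phi^{-1}$ is the end value of a propagator, whose flow moves $x_0$ to $y$ inside $L'$. We have $\tilde w\equiv V'\Phi\tilde v$, and therefore

$$\tilde w\equiv V'\,U^\flat\,V_y^{-1}\,\tilde v\qquad\text{near }y.$$

The flow of this product takes the germ of $L$ at $y$ to that of $L'$. The trajectory of $y$ runs to $x_0$ in $L$ and returns in $L'$. By Lemma 3 we can choose the paths so that this loop is contractible. Now apply Lemma 6. $\square$

Both $L$ and $L'$ are real analytic. Near $y\in Y$ we can thus choose an analytic Darboux chart in which $L=\{\xi=0\}$ and $L'=\{\xi=dS(x)\}$, with $S$ real analytic and $S(0)=0$. The critical set of $S$ is $Y$, and the kernel of its Hessian is $TL\cap TL'$. After shrinking the chart, $S$ vanishes on its critical set.

**Theorem 1** *For $y\in Y$ there are a real number $\theta_y$ and differential operators $D_j$, with $D_0$ a nowhere vanishing function, such that for all $f$ supported near $y$*

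$$\langle\tilde v,Q(f)\tilde w\rangle\equiv N\,e^{i\theta_y\kappa}\int_{\mathbf R^d}e^{i\kappa S(x)}\sum_j\hbar^j(D_jf)(x,dS(x))\,dx.\tag{8}$$

*Proof:* Combine Lemmas 8 and 9. The scalar propagator $U_1^0$ is an elliptic Fourier integral operator [GS]. It takes $b$ to a Lagrangian distribution on $L'$. As $L'$ is a graph, near the origin this distribution is $e^{i\theta_y\kappa}e^{i\kappa S}b'$, where $b'$ is a symbol with non-vanishing principal part. Apply $f^w$ and pair with $b$. $\square$

## 4) Lower Bounds in the Classical Limit

We first prove a lower bound for the integrals in (8). We then transfer it from smooth observables on $\tilde\Sigma$ to skeins in $M$.

### 4.1) Real Oscillatory Integrals

Let $S$ be real analytic near $0\in\mathbf R^d$, with $S(0)=0$. For $f$ supported near $0$ there is an expansion

$$I_S(f):=\int e^{i\kappa S}f\,dx\ \sim\ \sum_{\alpha,\,j}c_{\alpha,j}(f)\,\kappa^{-\alpha}(\log\kappa)^j.\tag{9}$$

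Here $\alpha\in\frac1D\mathbf Z_{\ge0}$ for some integer $D$, and $0\le j<d$. The $c_{\alpha,j}$ are distributions supported on the critical set. See [Ma], and Chapters 6 and 7 of [AGV]. In particular, an estimate $I_S(f)=o(\kappa^{-\nu})$ has the same meaning for integral and for real $\kappa$.

**Theorem 2** *Suppose $0$ is a critical point of $S$, at which the real critical set has dimension $z$. Then there are smooth $f$, supported arbitrarily close to $0$, for which $I_S(f)$ is not $o(\kappa^{-(d-z)/2})$.*

*Proof:* The case $z=d$ is trivial. Otherwise we proceed in three steps.

**Step 1: The complex critical point is isolated.** Let $\Delta\subset\mathbf C^d$ be a Milnor ball. Choose a small real ball, and a function $\psi\ge0$ on it that is zero near $0$ and one near the boundary. For small $\varepsilon>0$ let

$$\mathcal C=\{x+i\varepsilon\psi(x)\nabla S(x)\}.$$

On $\mathcal C$ we have $Im\,S\ge0$, strictly where $\psi>0$. So $\mathcal C$ defines an integral class

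$$\gamma\in H_d(\Delta,\Delta\cap\{Im\,S>0\})\cong\tilde H_{d-1}(\text{Milnor fiber}).$$

Let $f$ be holomorphic, and let $\chi$ be a cutoff near $0$. By non-stationary phase, $I_S(\chi f)$ agrees with $\int_{\mathcal C}e^{i\kappa S}f\,dx$ up to $O(\kappa^{-\infty})$. The latter has the same expansion as the Laplace integral

$$\int_0^{i\delta}e^{i\kappa t}\Big(\int_{\gamma(t)}\frac{f\,dx}{dS}\Big)dt,\tag{10}$$

see [Ma] and Chapter 11 of [AGV].

*We claim that $\gamma\ne0$.* Otherwise $\mathcal C$ is homologous to a compact chain on which $Im\,S>0$. Then $\int_{\mathcal C}e^{i\kappa(S+u\cdot x)}f\,dx$ is exponentially small for all small $u\in\mathbf R^d$ and all polynomials $f$.

However, $\nabla S$ is a finite map, so its Jacobian does not vanish identically. By Sard's theorem there are arbitrarily small $u$ for which $S+u\cdot x$ has real critical points, all of them non-degenerate and close to $0$. The deformed part of $\mathcal C$ still contributes $O(\kappa^{-\infty})$. Choose $f$ to vanish at all these points but one. Stationary phase then gives a non-zero term of order $\kappa^{-d/2}$, a contradiction.

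Let $H=\bigoplus H_\lambda$ be the reduced cohomology of the Milnor fiber in degree $d-1$, decomposed by the eigenvalues of the monodromy. Let $\mathcal N$ be the logarithm of the unipotent part of the monodromy. The class of $f\,dx/dS$ has an expansion

$$\sum_{\alpha>-1}\sum_j t^\alpha(\log t)^jA^f_{\alpha,j},\qquad A^f_{\alpha,j}\in H_\lambda,\quad\lambda=e^{-2\pi i\alpha},$$

where $A^f_{\alpha,j}$ is a non-zero multiple of $\mathcal N^jA^f_{\alpha,0}$.

We use Varchenko's theorem ([V], and Chapter 13 of [AGV]). Let $F^pH_\lambda$ be spanned by the coefficients $A^f_{\alpha,0}\in H_\lambda$, where $\alpha$ is the least exponent of $f$ and $\alpha\le d-1-p$. Let $W$ be the weight filtration of $\mathcal N$, centered at $d$ on $H_1$ and at $d-1$ on the other $H_\lambda$. Then $F$ and $W$ form a mixed Hodge structure.

Let $P$ be the span of all $A^f_{\alpha,j}$ with $\alpha\le\frac d2-1$. It is stable under $\mathcal N$. *We claim that $P+\bar P=H$.*

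Consider a piece of $Gr^WH_\lambda$ of type $(p,p')$, whose weight is at least the central one. Write $\lambda=e^{2\pi is}$ and $\bar\lambda=e^{2\pi is'}$ with $s,s'\in[0,1)$. The spaces $F^pH_\lambda$ and $F^{p'}H_{\bar\lambda}$ are spanned by coefficients with exponents at most

$$d-1-p-s\qquad\text{and}\qquad d-1-p'-s'.$$

If $\lambda\ne1$, then $p+p'\ge d-1$ and $s+s'=1$. If $\lambda=1$, then $p+p'\ge d$. In both cases the two bounds add up to at most $d-2$. Hence one of the two spaces lies in $P$.

It follows that $P+\bar P$ fills every graded piece of weight at least the central one. The other graded pieces are images of these under powers of $\mathcal N$. This proves the claim.

The class $\gamma$ is real and non-zero, so it cannot vanish on $P$. Thus some period in (10) contains a term $t^\alpha(\log t)^j$ with $-1<\alpha\le\frac d2-1$. For this $\alpha$ take the largest such $j$. It gives a non-zero term $\kappa^{-\alpha-1}(\log\kappa)^j$ in $I_S(\chi f)$, as required.

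**Step 2: The real critical point is isolated.** Suppose $I_S(f)=o(\kappa^{-d/2})$ for all $f$ supported in a small closed ball. By (9) and the Banach–Steinhaus theorem there are $\epsilon>0$, $l$, and $C$ with

$$|I_S(f)|\le C\,\|f\|_{C^l}\,\kappa^{-d/2-\epsilon}.\tag{11}$$

By approximation this holds for all $f$ of class $C^l$ supported in the open ball.

Łojasiewicz's inequality gives $|\nabla S|\ge c|x|^r$ for some $r$. Let $s=\tau\sum x_i^n$ with $n$ large. For generic real $\tau$, the function $S_1=S+s$ has an isolated complex critical point, by semicontinuity of the Milnor number.

Put $S_u=S+us$ for $u\in[0,1]$. If $n$ is large compared with $r$ and $l$, the vector field $-s\nabla S_u/|\nabla S_u|^2$ is of class $C^{l+2}$ and vanishes at $0$. Its flow is a local $C^{l+1}$-diffeomorphism that transforms $S_1$ into $S$. By a change of variables, (11) holds for $S_1$ as well. This contradicts Step 1.

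**Step 3: The general case.** Arbitrarily close to $0$ there is a point near which the critical set is a manifold of dimension $z$. Choose analytic coordinates $(s,u)\in\mathbf R^z\times\mathbf R^{d-z}$ in which it is $\{u=0\}$.

Take a resolution $\pi$ for which $S\circ\pi$ and the Jacobian of $\pi$ are locally monomials times units. By Sard's theorem and properness, there is an open set of values $s$ over which $s\circ\pi$ is a submersion on all strata. Let $s_0$ be such a value. Near $\pi^{-1}(s_0,0)$ we then have local coordinates $(s,u')$ in which $S\circ\pi$ is $\pm$ a monomial in $u'$.

For $f(u)$ of small support, the slice integrals $I_{S(s,\cdot)}(f)$ are therefore finite sums of monomial oscillatory integrals, with amplitudes depending smoothly on $s$. So they have expansions (9) that are uniform for $s$ near $s_0$, with coefficients continuous in $s$.

Suppose the theorem fails. Integrating against arbitrary test functions of $s$, we find $I_{S(s,\cdot)}(f)=o(\kappa^{-(d-z)/2})$ for all these $s$ and $f$.

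For fixed $s$, the critical points of $S(s,\cdot)$ near $u=0$ lie in $\{S=0\}$. For $u\neq0$ this set is a smooth hypersurface. Apply Sard's theorem to its projection to $s$. For almost all $s$ it follows that $u=0$ is an isolated real critical point of $S(s,\cdot)$. This contradicts Step 2. $\square$

Every amplitude supported near $0$ occurs in (8) up to $\equiv$, for a suitable symbol $f$, because $D_0$ is invertible. So Theorem 2 applies to (8) near every point of $Y$. In particular, the expansion of (8) is not identically zero near any such point. Comparing overlapping charts shows that $\theta_y$ is locally constant on $Y$ modulo $2\pi$.

### 4.2) The Contribution of a Component

For an observable $A$ on the original surface $\Sigma$ put $Z(A)=\langle v,Aw\rangle$. The components $C$ of $Rep(M)$ have disjoint compact images in the space $\mathbf R^N$ of generators for $\Sigma$. Let $\chi_C$ be a smooth function that is one near the image of $C$ and zero near the others. Put

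$$\nu_C=\tfrac12(g\dim G-\dim C).$$

**Lemma 10** *There are real numbers $\theta_C$, and distributions $c^C_{\alpha,j}$ supported on the image of $C$, such that*

$$Z(Op(F))\ \sim\ \sum_Ce^{i\theta_C\kappa}\sum_{\alpha,\,j}c^C_{\alpha,j}(F)\,\kappa^{-\alpha}(\log\kappa)^j,\tag{12}$$

*with indices as in (9). For every $C$, some $c^C_{\alpha,j}$ with $\alpha\le\nu_C$ is non-zero.*

*Proof:* Include among the generators for $\tilde\Sigma$ generators for $\Sigma$ and for $\Sigma'$, drawn on their respective sides. Let $B=Op(\chi)$, where $\chi\ge0$ depends only on the variables of $\Sigma'$, is positive at $\beta_0$, and has small support.

We check that every real point of $\tilde{\mathcal L}$ in the support of $\chi$ lies in $L$. Its restriction to the last $m$ generators is a real point near the good point $\beta_0$. After conjugation it is therefore some $\beta\in\mathcal U$. The whole representation is then irreducible. Being a real point, it is conjugate to its image under the conjugation of $G_{\mathbf C}$ that fixes $G$. The conjugating element centralizes $\beta$, and so it is central. Hence the representation has values in $G$. The same argument applies to $\varphi(\tilde{\mathcal L})$ and $L'$.

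Now consider $\langle\tilde v,B\,Op(F)\,\tilde w\rangle$ for any smooth $F$ in the variables of $\tilde\Sigma$, and use a partition of unity. By Lemma 1 and O1, only a neighborhood of a compact subset of $Y$ contributes. There we apply Theorem 1 and (9). We obtain $N$ times an expansion of the form (12), whose coefficients are distributions in $F$ supported on $Y$. There is one frequency for each $C$, since $(C\times\mathcal U)/G$ is connected.

Likewise, by Lemma 8 and (6), $\langle\tilde v,B\tilde v\rangle$ is $N$ times an invertible power series. If $F$ depends only on the variables of $\Sigma$, Lemma 2 gives

$$Z(Op(F))=\frac{\langle\tilde v,B\,Op(F)\,\tilde w\rangle}{\langle\tilde v,B\tilde v\rangle}.\tag{13}$$

This proves (12).

Suppose all $c^C_{\alpha,j}$ with $\alpha\le\nu_C$ vanish. Then $Z(Op(\chi_C)a)=o(\hbar^{\nu_C})$ for all $a\in\mathcal A$. For $\tilde a\in\tilde{\mathcal A}$, Lemma 2 yields

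$$\langle\tilde v,B\,Op(\chi_C)\,\tilde a\,\tilde w\rangle=\sum_jZ(Op(\chi_C)a_j)\,\langle v',Ba_j'v'\rangle=o(\hbar^{\nu_C}).$$

So in the expansion of $F\mapsto\langle\tilde v,B\,Op(\chi_C)\,Op(F)\,\tilde w\rangle/N$, the coefficients with $\alpha\le\nu_C$ vanish on polynomials. Being compactly supported distributions, they vanish identically.

Choose $\eta\in C$ at which $C$ has its full dimension, and let $y=[\eta,\beta_0]$. The observable $B\,Op(\chi_C)$ is elliptic at $y$. Hence $\langle\tilde v,Q(f)\tilde w\rangle=o(\hbar^{\nu_C})$ for all $f$ supported near $y$. By (5), the critical set of $S$ has codimension $2\nu_C$ at $y$. This contradicts Theorems 1 and 2. $\square$

### 4.3) Main Result, Applications, and Open Questions

**Theorem 3** *Let $M$ be a closed, connected, oriented 3-manifold, and let $G$ be a compact, simple, simply connected Lie group.*

1. *For every component $C$ of $Hom(\pi_1M,G)$ there are a skein $\Gamma$ in $M$ and $c>0$ such that*
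$$|\mathcal V_\kappa(M,\Gamma)|\ge c\,\kappa^{\dim C/2}\qquad\text{for all large }\kappa.$$
*In particular, the estimate (2) holds.*

2. *The dimension of the generic skein module $Sk_G(M)$ is at least the number of components of $Hom(\pi_1M,G)$. In particular, $Sk_G(M)\neq0$.*

3. *For every skein, $\mathcal V_\kappa(M,\Gamma)=O(\kappa^{z/2})$, where $z$ is the maximum over $\eta\in Hom(\pi_1M,G)$ of the dimension of the cocycle space $Z^1(\pi_1M;\mathfrak g_\eta)$. So the best exponent in Part 1 is sharp whenever $z=\dim Hom(\pi_1M,G)$.*

*Proof:* For Part 1, consider the finitely many distributions $c^{C'}_{\alpha,j}$ with $\alpha\le\nu_C$, for all components $C'$. They define a continuous map from smooth functions to a finite dimensional space. Polynomials have a dense image under it, and hence the same image.

By Lemma 10 there is a function $\chi_CF$ on which those with $C'\ne C$ vanish, while some $c^C_{\alpha,j}$ does not. Choose a polynomial $P$ with the same values, and let $\Gamma=Op(P)\in\mathcal A$. The leading term of (12) is then a single term, so that $|Z(\Gamma)|\ge c\,\kappa^{-\nu_C}$. Now use (4) and ${\tt x}\asymp\kappa^{\dim G/2}$.

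For the second inequality in (2), note that a free quotient of $\pi_1M$ of rank $\varrho(M)$ embeds $G^{\varrho(M)}$ in $Rep(M)$.

For Part 2, let $\mathbf K$ be the fraction field of $\mathbf C[[\hbar^{1/D}]][\log\kappa]$. Let $Z_C(a)\in\mathbf K$ be the expansion of $e^{-i\theta_C\kappa}Z(Op(\chi_C)a)$. This is ${\sf R}$-linear in $a\in\mathcal A$, and it vanishes if $aw=0$. If $a^*v=0$, then

$$Z(Op(\chi_C)a)=Z\big([Op(\chi_C),a]\big).$$

The symbol of this commutator vanishes near the image of $Rep(M)$, since $\chi_C$ is locally constant there. So by (12) we get $Z_C(a)=0$ again. By Lemma 1, each $Z_C$ is therefore a linear map $Sk_G(M)\to\mathbf K$.

Suppose $\sum\lambda_CZ_C=0$ with $\lambda_C\in\mathbf K$, and clear denominators. Every coefficient of this relation is a distribution that vanishes on polynomials, and so vanishes identically. The terms for different $C$ have disjoint supports. Hence $\lambda_CZ_C=0$ for each $C$. As $Z_C\ne0$ by Lemma 10, all $\lambda_C$ are zero. So the $Z_C$ are linearly independent over $\mathbf K$, which gives the bound.

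For Part 3, the Hessian of $S$ at $[\eta,\beta]$ has rank $g\dim G-\dim Z^1(\pi_1M;\mathfrak g_\eta)$. By stationary phase in the non-degenerate directions, each integral (8) is $O(\kappa^{-(g\dim G-z)/2})$. Now use (13) and (4). $\square$

For $G=SU(2)$ the skein module is that of the Kauffman bracket, so that we obtain:

**Corollary 4** *The Kauffman bracket skein module over $\mathbf Q(A)$ of a closed, oriented 3-manifold is never zero.*

The bound in Part 2 is attained, for example, by $S^1\times S^2$ and by the lens spaces when $G=SU(2)$. Letting the group vary gives a recognition result.

**Corollary 5** *A rational homology sphere $M$ is $S^3$ if and only if $\dim Sk_{SU(N)}(M)=1$ for all $N\ge2$.*

*Proof:* The skein modules of $S^3$ are one-dimensional. If $M\neq S^3$, then by geometrization $\pi_1M$ is non-trivial and residually finite [He]. So it has a non-trivial representation in some $SU(N)$. The trivial representation is an isolated point of $Rep(M)$, because $H^1(M;\mathbf R)=0$. Thus $Rep(M)$ has at least two components. $\square$

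Two questions from [Ke] remain open here. We have treated only closed manifolds, whereas the estimate was proposed also for the norms of the maps assigned to cobordisms with boundary. And for the bare invariant, Lemma 10 leads to the question of when the distributions $c^C_{\alpha,j}$, which we have shown to be non-zero, cancel on the constant function.

## Appendix

### A.1) Proof of the Product Formula

Put $E(t)=e^{it\cdot a}$. We call an operator valued function a *remainder of order $J$* if it and each of its derivatives is $O(\hbar^J)$ times a polynomial in the variables.

Let $A=it\cdot a$. By S1, $(ad\,A)^jb\in\hbar^j\mathcal A[t]$ for $b\in\mathcal A$. Since $E$ is unitary, Taylor's formula gives, for $u\in[0,1]$,

$$e^{u\,ad\,A}b=b+\sum_{1\le j<J}\hbar^ju^jb_j(t)+(\text{remainder of order }J),\qquad b_j\in\mathcal A[t].\tag{14}$$

We claim that for all $b$ and $J$ there are polynomials $P_j$ with

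$$b\,E(t)=\sum_{j<J}\hbar^jP_j(t,-i\partial_t)E(t)+(\text{remainder of order }J),\tag{15}$$

where $P_0$ depends only on $-i\partial_t$ and represents $\sigma(b)$. We use induction on $J$, the case $J=0$ being S2. Duhamel's formula reads

$$-i\partial_lE=\Big(\int_0^1e^{u\,ad\,A}a_l\,du\Big)E.$$

Together with (14), it shows that $b'a_lE$ equals $-i\partial_l(b'E)$ plus $\hbar$ times terms covered by the case $J-1$. Induction on the degree then proves (15) for monomials in the $a_l$. Any $b$ is a combination of such monomials plus an element of $\hbar\mathcal A$. This proves the claim.

Now let $A=is\cdot a$ and $A'=it\cdot a$. The unitary $T(u)=e^{uA}e^{uA'}e^{-u(A+A')}$ satisfies

$$\partial_uT=e^{u\,ad\,A}\big(A-e^{u\,ad\,A'}A\big)\,T.\tag{16}$$

By (14), the coefficient is a series in $\hbar$ over $\mathcal A[u,s,t]$, which begins with $u[A,A']$. Iterating the integral equation expresses $T(1)=1+\frac12[A,A']+\cdots$ as a series over $\mathcal A[s,t]$, up to a remainder of any order.

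Apply (15) to $E(s)E(t)=T(1)E(s+t)$, and integrate against $\hat F(s)\hat F'(t)$. Powers of $s$ and $t$ become derivatives of $F$ and $F'$, and derivatives of $E$ become multiplications by coordinates. This gives the $B_j$, with $B_0$ and $B_1$ as stated. The errors are bounded by finitely many seminorms of $F$ and $F'$. $\square$

### A.2) Construction of the Local Model

For $t\in\mathbf R^{2d}$ let $\ell_t$ be the linear function for which $T^0(t)=\exp(i\ell_t^w/\hbar)$ is the Weyl translation by $t$. These operators satisfy $T^0(s)T^0(t)=c(s,t)T^0(s+t)$, with a bicharacter $c$.

Let $\chi_0$ be a real cutoff in the chart that is one on the ball of radius $20\varepsilon$. Put $T(t)=\exp(iQ(\chi_0\ell_t)/\hbar)$, which is unitary. For $f,h$ supported in the $\varepsilon$-ball, and uniformly for $|s|,|t|\le5\varepsilon$, we have:

$$T(t)Q(f)T(t)^{-1}\equiv Q(f(\cdot-t)),\tag{17}$$

$$T(s)T(t)Q(h)\equiv c(s,t)\,T(s+t)Q(h),\tag{18}$$

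$$Q(f)Q(h)\equiv\int\hat f(s)\,T(\hbar s)Q(h)\,ds,\qquad\text{where}\quad f=\int\hat f(s)\,e^{i\ell_s}ds.\tag{19}$$

Formula (17) is Egorov's theorem, which is exact for linear symbols and the Moyal product. Formula (18) follows from (16), because the commutator of the two generators is a scalar on the region concerned.

For (19), Duhamel's formula gives $T(\hbar s)Q(h)\equiv Q(e^{i\ell_s}\star h)$ for $|s|\le\hbar^{-1/2}$, with errors $O(\hbar^J)$ times a polynomial in $s$. The remaining range of $s$ contributes $O(\hbar^\infty)$, since $\hat f$ decreases rapidly.

Choose a real function $\gamma$ supported in the $\varepsilon$-ball, with $\int\gamma^2=1$. Define a map to $L^2(\mathbf R^{2d};\mathcal V_\kappa(\tilde\Sigma))$ by

$$(Ju)(t)=Q(\gamma)\,T(t)^{-1}u\quad\text{for }|t|\le4\varepsilon,$$

and by zero otherwise. It is uniformly bounded. By (17), the cutoff in $t$ has a negligible effect on vectors $T(s)Q(h)u$ with $|s|\le\varepsilon$. Also by (17),

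$$J^*J\,Q(h)\equiv Q\Big(\int_{|t|\le4\varepsilon}(\gamma\star\gamma)(\cdot-t)\,dt\Big)Q(h)\equiv Q(h),$$

because $\int\gamma\star\gamma=\int\gamma^2=1$.

By (18) we have $JT(s)Q(h)\equiv T^{reg}(s)JQ(h)$ for $|s|\le\varepsilon$, where

$$(T^{reg}(s)\psi)(t)=c(-t,s)\,\psi(t-s).$$

The unitaries $T^{reg}(s)$ satisfy the Weyl relations exactly. The Stone–von Neumann theorem therefore identifies the target of $J$ with some $L^2(\mathbf R^d;E)$, on which $T^{reg}=T^0\otimes1$. Integrating against $\hat f$ and using (19), we obtain $JQ(f)Q(h)\equiv f^wJQ(h)$. $\square$
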